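\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\QP}{\mathsf{DTIME}(n^{\mathrm{polylog}(n)})}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}

\title{Inapproximability of Scheduling Simultaneous Multicasts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the simultaneous multicast problem, each of several packets must be spread along its own given tree in a network whose edges carry one packet per round, and the goal is to finish as early as possible. When the trees are paths, this is store-and-forward packet routing, which has a constant-factor approximation by the congestion-plus-dilation theorem of (Leighton, Maggs, and Rao, 1994). For general trees, (Haeupler, Hershkowitz, and Wajc, 2021) showed that congestion plus dilation can be far below the optimum, and their schedules give an $O(\log n)$-approximation on $n$ vertices. Whether some other method achieves a constant factor has remained open.

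\smallskip
We show that no constant factor is achievable unless $\mathsf P=\NP$. For trees of depth at most $D$, where factor $D$ is trivial, every factor below $\lfloor D/2\rfloor$ is NP-hard. Unless NP has quasi-polynomial-time algorithms, there is no $(\log n)^{1/4-\eta}$-approximation for any $\eta>0$. The latter bound also holds for scheduling unit jobs on prescribed machines under forest precedence constraints. For forests of fixed height $m$, we show that the approximation threshold is exactly $m$.

\smallskip
The reduction starts from Label Cover. A satisfying labeling colors the packets, and the color classes pass through the network in a pipeline. When no good labeling exists, a Ramsey-type argument finds a branch on which a packet waits behind many others again and again.
\end{abstract}

\tableofcontents

\section{Introduction}

Store-and-forward routing is a basic model of communication in networks. Time proceeds in rounds, an edge carries one packet per round, and packets may wait at vertices. Once the routes are fixed, two quantities bound the length of a schedule from below. The \emph{congestion} $C$ is the largest number of packets that use one edge, and the \emph{dilation} $D$ is the largest distance that a packet travels. Leighton, Maggs, and Rao~\cite{LMR94} proved that packets routed along paths can always be delivered in $O(C+D)$ rounds. Such a schedule can be found in polynomial time~\cite{LMR99}, so the problem has a constant-factor approximation.

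\emph{Simultaneous multicast} is the version in which a packet has many recipients. Each packet comes with a rooted tree, and it is copied wherever the tree branches. Haeupler, Hershkowitz, and Wajc~\cite{HHW21} showed that the theorem of~\cite{LMR94} fails here: some instances need $\Omega(CD)$ rounds. They also constructed schedules of length $O(C+D+\log^2 n)$ on $n$-vertex networks. Taking the better of such a schedule and the trivial one of length $CD$ gives an $O(\log n)$-approximation. Their lower bound shows that $C+D$ is a poor estimate of the optimum, but it does not exclude an algorithm that uses a better estimate. To our knowledge, the only inapproximability known for multicast was the small constant factor inherited from paths~\cite{PSW09}.

The same gap appears in machine scheduling. If edges are viewed as machines, multicast is a problem about unit jobs with prescribed machines and forest precedence constraints. Kumar, Marathe, Parthasarathy, and Srinivasan~\cite{KMPS09} gave polylogarithmic approximations for forests, even on unrelated machines. Chains are already hard to approximate within nearly logarithmic factors when job lengths vary~\cite{MS11}, but for unit jobs the known bound was $5/4$~\cite{WHH97}. With arbitrary precedence constraints one obtains the unique-machine precedence scheduling problem of Davies et al.~\cite{DKRSTZ22}. For unit jobs in that model, Guruswami, Ren, and Tang~\cite{GRT26} recently ruled out every constant factor, and a factor $(\log N)^{\gamma}$ for some $\gamma>0$ unless $\NP\subseteq\QP$. Their argument needs jobs with many immediate predecessors as well as jobs with many immediate successors, so it does not apply to forests.

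We prove that simultaneous multicast has no constant-factor approximation, and that its best approximation ratio is polylogarithmic.

\begin{theorem}\label{thm:np}
For every integer $D\ge4$ and every $\eta>0$, it is NP-hard to approximate simultaneous multicast within a factor $\lfloor D/2\rfloor-\eta$ on instances of dilation at most $D$. In particular, every constant factor is NP-hard.
\end{theorem}

\begin{theorem}\label{thm:quasi}
Unless $\NP\subseteq\QP$, for no $\eta>0$ does simultaneous multicast on $n$-vertex networks have a polynomial-time $(\log n)^{1/4-\eta}$-approximation.
\end{theorem}

The trivial schedule is a $D$-approximation, so Theorem~\ref{thm:np} is tight up to a factor of about two. For forest scheduling our bound in terms of the height is exact.

\begin{theorem}\label{thm:forest}
For every integer $m\ge2$ and every $\eta>0$, unit-length forest scheduling on forests of height $m$ is NP-hard to approximate within $m-\eta$, while factor $m$ is achievable in polynomial time. Unless $\NP\subseteq\QP$, the problem on $N$ jobs has no polynomial-time $(\log N)^{1/4-\eta}$-approximation.
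\end{theorem}

Theorem~\ref{thm:forest} extends both main theorems of~\cite{GRT26} to forests. It also applies to the unrelated-machine problem of~\cite{KMPS09} with all processing times in $\{1,\infty\}$. Reversing time carries our bounds over to in-forests, and to simultaneous convergecasts, in which each tree aggregates values from its leaves to its root. We do not determine the optimal exponent of $\log n$ for multicast, which now lies between $1/4$ and $1$.

\subsection{Proof overview}

We describe the reduction for forests. Each packet is represented by many jobs, its \emph{copies}, arranged in $m$ levels. A busy machine holds copies of $h$ different packets. We want makespan about $h$ in the Yes case and about $mh$ in the No case.

\paragraph{Making packets late.}
Ignore the Yes case for a moment. Suppose that every packet in a large set $P$ has a copy that finishes at time $\theta$ or later, and that any $h$ of these copies have children on a common machine. On each such machine, half of the jobs finish after time $\theta+h/2$. By averaging, there is one set $e$ of $h-1$ packets such that, for half of the packets $x\in P\setminus e$, the copy of $x$ on the machine for $e\cup\{x\}$ is this late. We repeat the argument with these copies. After $m$ levels a copy is named by its packet and $m$ sets. An instance containing all such copies therefore has size $|P|^{O(hm)}$ and optimum at least $mh/2$. Providing a branch for every guess of the late packets is the idea behind the lower bound of~\cite{HHW21}. Keeping one history common to all surviving packets, which keeps the instance small, is the device used by Erd\H{o}s and Rado~\cite{ER52} to bound hypergraph Ramsey numbers.

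\paragraph{Keeping packets on time.}
Suppose that the packets have $k$ colors and that each machine sees about $h/k$ packets of each color. Then level $t$ can serve color $c$ in the $(t+c)$-th time slot of length $h/k$, for a total of about $h$ when $k\gg m$. Balanced colorings are used as pipelined time slots in this way in~\cite{GRT26}.

Our coloring comes from Label Cover. A packet is a pair $(w,g)$, where the \emph{view} $w$ is a tuple of $m$ vertices and $g$ is a hash function. Its color is the hash of the labels of $w$. A machine takes a group of $b$ packets from each of $L$ views. For any large set of hash functions, only a short list of labelings makes the colors unbalanced. Much as in Feige's reduction for set cover~\cite{Fei98}, we require the lists of the $L$ groups to be mutually inconsistent. A satisfying labeling can then unbalance at most one group. In the No case, the lists of random views with a common neighbor are usually inconsistent, so the machines needed to make packets late do exist. Fixing the other $L-1$ groups, however, confines the surviving views to the neighborhood of one vertex, where no hardness remains. This is why a view has $m$ coordinates: level $t$ uses only coordinate $t$.

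\paragraph{The exponent.}
A random group is only roughly balanced, and requiring balance at every level under all unlisted labelings would force $b$ to be about $m^2$. Instead we bound the imbalance that a view accumulates over all levels, and let the groups take turns on each machine. Then $k$, $b$ and $L$ can all be $\widetilde O(m)$. The name of a copy mentions $\widetilde O(m^2)$ views, each with a history of $\widetilde O(m^2)$ bits. Thus $\log n=\widetilde O(m^4)$, while the gap is $\widetilde\Omega(m)$.

Section~\ref{sec:pre} defines the problems. Section~\ref{sec:reduction} gives the reduction and proves the three theorems, and Section~\ref{sec:hash} constructs the hash family.

\section{Preliminaries}\label{sec:pre}

\begin{definition}[Simultaneous Multicast]
An instance is a simple undirected graph together with a family of rooted subtrees, one for each packet. Initially each packet is at the root of its tree. In each round $1,2,\dots$, every edge carries at most one packet. A packet may cross an edge of its tree, from parent to child, if the parent held it before the round. Vertices keep the packets they receive and may use many edges at once. The objective is to minimize the number of rounds until every packet has reached all vertices of its tree. The congestion $C$ is the largest number of trees containing one edge, and the dilation $D$ is the largest depth of a tree.
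\end{definition}

\begin{definition}[Unit-Length Forest Scheduling]
An instance is a rooted forest whose nodes are jobs, together with one prescribed machine for each job. A schedule gives each job $z$ a positive integer completion time $f(z)$. Jobs on the same machine must get distinct times, and each job must get a later time than its parent. The objective is to minimize $\max_z f(z)$. The height is the largest number of jobs on a root-to-leaf path.
\end{definition}

Serving one depth at a time costs at most $C$ rounds per depth, and $\OPT\ge C$. This is the trivial $D$-approximation. The same argument gives an $m$-approximation for forests of height $m$.

\begin{definition}[Label Cover]
An instance $\Psi$ consists of a simple bipartite graph $(V,U,\cE)$ in which all vertices of $V$ have the same positive degree, alphabets $\Sigma$ and $\Gamma$, and a map $\pi_{vu}:\Sigma\to\Gamma$ for each edge $vu\in\cE$. A labeling $\lambda$ maps $V$ to $\Sigma$ and $U$ to $\Gamma$. It satisfies the edge $vu$ if $\pi_{vu}(\lambda(v))=\lambda(u)$.
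\end{definition}

We use the standard consequence of the PCP theorem and parallel repetition.

\begin{lemma}[\cite{ALMSS98,Raz98}; see also \cite{Fei98}]\label{lem:lc}
There is an absolute constant $a$ with the following property. For every $0<\delta\le1/2$, a 3SAT formula of size $n_0$ can be transformed deterministically, in time $n_0^{O(\log(1/\delta))}$, into a Label Cover instance with $|\Sigma|\le\delta^{-a}$ such that:
\begin{itemize}
\item (Yes) If the formula is satisfiable, some labeling satisfies every edge.
\item (No) Otherwise, every labeling satisfies at most a $\delta$ fraction of the edges.
\end{itemize}
\end{lemma}

\section{A Reduction from Label Cover to Simultaneous Multicast}\label{sec:reduction}

\begin{theorem}\label{thm:reduction}
Given a 3SAT formula of size $n_0$ and an integer $m\ge2$, one can deterministically construct an integer $h\ge1$, a multicast instance $\cM$ of dilation $2m$, and a forest instance $\cF$ of height $m$ with $\OPT(\cF)\le\OPT(\cM)$, in either of the following two settings.
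\begin{enumerate}
\item[(A)] Both $m$ and an integer $1/\eps\ge2$ are fixed. The running time is polynomial in $n_0$. In the Yes case $\OPT(\cM)\le(1+\eps)^7h$, and in the No case $\OPT(\cF)\ge(1-\eps)mh$.
\item[(B)] We have $m\ge\log_2n_0$. The running time is $2^{O(m^4\log^5m)}$. In the Yes case $\OPT(\cM)\le18h$, and in the No case $\OPT(\cF)=\Omega(hm/\log m)$.
\end{enumerate}
\end{theorem}

The colors come from a hash family. Let $P$ be a nonempty family of functions into $[k]$. Call an input $\sigma$ \emph{heavy for $P$} if, for some $c\in[k]$, more than $(1+\eps)|P|/k$ members $g\in P$ have $g(\sigma)=c$. Families are indexed, so two distinct members may define the same function.

\begin{lemma}[Short Lists]\label{lem:hash}
Let $k\ge2$ be a power of two, let $1/\eps\ge2$ and $d\ge1$ be integers, and let $0<\rho<1$. Put
\[
s=\lceil3\eps^{-1}\ln(2/\rho)\rceil,\qquad \ell=2ks/\eps.
\]
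For every power of two $q\ge d\ell^2k^s$, there is a family $G$ of $q^{s+1}$ functions $\{0,1\}^d\to[k]$, computable in time $\mathrm{poly}(|G|,2^d)$, such that every $P\subseteq G$ with $|P|\ge\rho|G|$ has fewer than $\ell$ heavy inputs.
\end{lemma}

We prove Lemma~\ref{lem:hash} in Section~\ref{sec:hash}.

\subsection{Construction}

\paragraph{Parameters.}
The two settings use the same construction with different values of three parameters:
\[
\text{(A)}\quad \eps\text{ as given},\ \ \rho=(\eps/16)^m,\ \ \Lambda=(32/\eps^2)^m;
\qquad
\text{(B)}\quad \eps=\tfrac12,\ \ \rho=\tfrac1{2m},\ \ \Lambda=128.
\]
Let $k$ be the least power of two with $k\ge m/\eps$, and let $s$ and $\ell$ be as in Lemma~\ref{lem:hash}. For a positive integer $b$, put
\[
L=b/\eps,\qquad h=Lb,\qquad \delta=\frac1{2\Lambda L^2\ell^2},\qquad d=\lceil am\log_2(1/\delta)\rceil.
\]
Fix the least $b$ for which
\begin{equation}\label{eq:b}
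\eps^2b\ \ge\ d+k+m+m\ln(4L).
\end{equation}
It exists because the right side grows only logarithmically in $b$. Let $\Psi$ be the Label Cover instance given by Lemma~\ref{lem:lc} for this $\delta$, and identify $\Sigma^m$ with a subset of $\{0,1\}^d$. Let $G$ be the family from Lemma~\ref{lem:hash} for the least power of two $q\ge\max\{d\ell^2k^s,\,2b/\rho\}$. In particular, $\rho|G|\ge2b$.

\paragraph{Packets and Tracks.}
A \emph{view} is a tuple $w\in V^m$, and a \emph{packet} is a pair $(w,g)\in V^m\times G$. A \emph{track} of length $t\in\{0,\dots,m\}$ is a sequence
\[
\beta=\bigl(w;(S_1,Z_1),\dots,(S_t,Z_t)\bigr),
\]
where $w$ is a view, $S_j\subseteq G$ has at most $b$ elements, and $Z_j\subseteq\Sigma$ has at most $\ell$ elements. One should think of $S_j$ as a group of packets with view $w$ that share a machine at level $j$. The \emph{list} $Z_j$ names the labels of $w_j$ under which this group is allowed to be unbalanced. We write $\circ$ for appending an entry to a sequence, and $\beta^-$ for $\beta$ without its last entry.

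For $j\le t$, a tuple $\sigma\in\Sigma^m$, and an interval $I\subseteq[k]$, let
\[
x^\beta_j(\sigma,I)=
\begin{cases}
0&\text{if }\sigma_j\in Z_j,\\
|\{g\in S_j:g(\sigma)\in I\}|&\text{otherwise,}
\end{cases}
\qquad
\kappa(I)=\Bigl(1+\frac{\eps(1+\eps)|I|}{k}\Bigr)^b.
\]
A \emph{staircase} is a sequence of integers $1=c_0\le c_1\le\dots\le c_m\le k$. Its intervals are $I_j=\{c_{j-1},\dots,c_j\}$. There are at most $2^{k+m}$ staircases, and each has $\sum_j|I_j|\le k+m$. We measure the imbalance of $\beta$ by an exponential potential, in the style of a pessimistic estimator~\cite{Rag88}:
\[
\Phi(\beta)=\sum_{\sigma\in\Sigma^m}\ \sum_{\text{staircases}}\ \prod_{j=1}^t\frac{(1+\eps)^{x^\beta_j(\sigma,I_j)}}{\kappa(I_j)}.
\]
The track is \emph{safe} if, for each $j\le t$, its prefix of length $j$ has potential at most $2^{d+k+m}(4L)^j$. Every track of length $0$ is safe. Appending $(\emptyset,\emptyset)$ preserves safety. So does deleting an element $g$ from the last set $S_t$, and we write $\beta-g$ for the resulting track.

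\paragraph{Jobs.}
A \emph{context} of length $t$ is a sequence $K=(E_1,\dots,E_t)$, where $E_j$ is a set of at most $L-1$ tracks of length $j$. For $t\in[m]$, the jobs of \emph{level} $t$ are all triples
\[
(K,\beta,g),
\]
where $K$ is a context of length $t$, $\beta$ is a safe track of length $t$, and $g\in G$. This job is a \emph{copy} of the packet $(w,g)$, where $w$ is the view of $\beta$. For $t\ge2$ its parent is $(K^-,\beta^-,g)$, a copy of the same packet. The jobs of level $1$ are the roots.

\paragraph{Machines.}
A \emph{gate} of level $t\in[m]$ is a pair $(K,F)$, where $K$ is a context of length $t-1$ and $F=\{\gamma_1,\dots,\gamma_L\}$ is a set of $L$ safe tracks of length $t$ satisfying two conditions. Write $w^i$ for the view of $\gamma_i$ and $(S^i,Z^i)$ for its last entry.
\begin{enumerate}
\item[(G1)] The views $w^1,\dots,w^L$ are distinct, and $|S^i|=b$ for every $i$.
\item[(G2)] Some $u\in U$ is adjacent to all of $w^1_t,\dots,w^L_t$, and the $L$ sets $\pi_{w^i_tu}(Z^i)$ are pairwise disjoint.
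\end{enumerate}
Each gate is a machine. It holds the $h=Lb$ jobs
\begin{equation}\label{eq:gatejobs}
\bigl(K\circ(F\setminus\{\gamma_i\}),\ \gamma_i-g,\ g\bigr),\qquad i\in[L],\ g\in S^i,
\end{equation}
which are copies of distinct packets. For fixed $i$, these jobs form the $i$-th \emph{group} of the gate. The job \eqref{eq:gatejobs} determines $\gamma_i$, and hence $(K,F)$, so no job lies on two gates. Every other job gets a private machine. This defines $\cF$.

\paragraph{The Network.}
Create a source vertex for each packet. For each machine create two new vertices, its \emph{tail} and its \emph{head}, joined by a \emph{machine edge}. For each job $z$ add an edge, the \emph{link} of $z$, that ends at the tail of the machine of $z$. The link starts at the head of the machine of the parent of $z$, or at the source of the packet if $z$ has level $1$. The tree of a packet consists of the links and machine edges of all its copies. A packet has at most one copy on each machine, so this is a tree of depth $2m$ rooted at the source. This defines $\cM$.

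\begin{lemma}\label{lem:network}
Distinct jobs have links with distinct pairs of endpoints, so the network is simple and each link lies in one tree. Moreover, $\OPT(\cF)\le\OPT(\cM)$.
\end{lemma}

\begin{proof}
Two links with the same endpoints must belong to two jobs on one gate $(K,F)$. At level $1$ these links start at different sources. At a higher level, the two parents are $(K,\gamma_i^-,g)$ and $(K,\gamma_j^-,g')$ with $(i,g)\ne(j,g')$. Suppose that they share a machine, which must be a gate $(K^-,F')$. The last entry of $K$ is $F'\setminus\{\zeta\}$ for a unique $\zeta\in F'$. By \eqref{eq:gatejobs}, $\gamma_i^-=\zeta-g$ and $\gamma_j^-=\zeta-g'$. Thus $\gamma_i$ and $\gamma_j$ have the same view, and $i=j$ by (G1). Then $\zeta-g=\zeta-g'$, so $g=g'$, a contradiction.

Given a schedule for $\cM$, let $f(z)$ be the first round in which the packet of $z$ crosses the machine edge of $z$. This is a feasible schedule for $\cF$.
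\end{proof}

\paragraph{Running Time.}
There are at most $B=|V|^m(|G|+1)^{bm}(|\Sigma|+1)^{\ell m}$ tracks of each length. Hence there are at most $(B+1)^{Lm}$ contexts of each length, and at most that many candidate gates at each level. A potential is a sum of at most $2^{d+k+m}\le B$ explicit rational numbers. The construction therefore takes time
\[
\exp\Bigl(O\bigl(Lm^2(\log|\Psi|+b\log|G|+\ell\log|\Sigma|)\bigr)\Bigr).
\]
In setting (A), everything here except $|\Psi|=\mathrm{poly}(n_0)$ is constant. In setting (B), we have $k=O(m)$ and $s=O(\log m)$, and each of $\ell,b,L,d$ is $O(m\log m)$. Consequently $\log|\Sigma|=O(\log m)$, $\log|\Psi|=O(m\log m)$, and $\log|G|=O(\log^3m)$. The running time is $2^{O(m^4\log^5m)}$.

\subsection{Completeness}

Let $\lambda$ satisfy every edge of $\Psi$, and write $\lambda(w)=(\lambda(w_1),\dots,\lambda(w_m))$. Give the packet $(w,g)$, and each of its copies, the \emph{color} $g(\lambda(w))$. Each group will send its packets in order of color. We bound the waiting time by a delay-sequence argument (cf.~\cite{LMRR94}), with staircases as the delay sequences.

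\begin{lemma}[Completeness]\label{lem:complete}
In the Yes case, $\OPT(\cM)\le(1+\eps)^7h$.
\end{lemma}

\begin{proof}
Divide time into \emph{frames} of $L+b+1$ rounds, numbered from $1$. To \emph{serve} a job in a frame is to send its packet over its link in the first round of the frame, and over its machine edge in one of the other rounds. By Lemma~\ref{lem:network}, links cause no conflicts. It therefore suffices to serve every job in a later frame than its parent, with at most $L+b$ jobs per machine in each frame.

For a safe track $\beta$ of length $t$ with view $w$, define deadlines $\varphi_\beta(c)$ for $c\in[k]$. They are $0$ if $t=0$, and otherwise
\[
\varphi_\beta(c)=1+\max_{c'\le c}\Bigl(\varphi_{\beta^-}(c')+x_t^\beta\bigl(\lambda(w),\{c',\dots,c\}\bigr)\Bigr).
\]
We will serve each job $(K,\beta,g)$ of color $c$ in a frame numbered in
\begin{equation}\label{eq:window}
\bigl(\varphi_{\beta^-}(c),\ \varphi_\beta(c)\bigr].
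\end{equation}
This ensures that every job is served after its parent.

Call the $i$-th group of a level-$t$ gate \emph{exempt} if $\lambda(w^i_t)\in Z^i$. In that case $\lambda(u)\in\pi_{w^i_tu}(Z^i)$ for the vertex $u$ in (G2), so a gate has at most one exempt group. Serve each job in an exempt group, and each job on a private machine, in frame $\varphi_{\beta^-}(c)+1$. This frame lies in \eqref{eq:window}.

Now take a group that is not exempt, with track $\gamma$, view $w$, and last set $S$. Order its jobs by nondecreasing color. Serve each job in the first frame that comes after both frame $\varphi_{\gamma^-}(c)$, where $c$ is its color, and the frame of the preceding job, if there is one. Consider the job of some $g\in S$, with color $c$. Among the jobs up to and including this one, take the last that is served in frame exactly $\varphi_{\gamma^-}(c')+1$, where $c'$ is that job's color. The first job in the order has this property, so such a job exists. The jobs from it to the job of $g$ occupy consecutive frames and have colors in $I=\{c',\dots,c\}$. The frame of $g$ is therefore at most
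\[
\varphi_{\gamma^-}(c')+x_t^{\gamma}(\lambda(w),I)
=\varphi_{\gamma^-}(c')+1+x_t^{\gamma-g}(\lambda(w),I)
\le\varphi_{\gamma-g}(c).
\]
So \eqref{eq:window} holds for this job too. In each frame, a gate serves at most $b$ jobs of an exempt group and at most one job of every other group, as required.

It remains to bound the deadlines. Unrolling the recursion gives $\varphi_\beta(c)\le m+X$, where $X=\sum_{j\le t}x_j^\beta(\lambda(w),I_j)$ for some staircase. Keep only the corresponding term of $\Phi(\beta)$. By safety, \eqref{eq:b}, and $m\le\eps k$,
\[
(1+\eps)^X\le\Phi(\beta)\prod_{j\le t}\kappa(I_j)
\le\exp\Bigl(\eps^2b+\eps(1+\eps)b\,\frac{k+m}{k}\Bigr)
\le\exp\bigl(\eps(1+\eps)^3b\bigr).
\]
Since $\ln(1+\eps)\ge\eps/(1+\eps)$, we get $X\le(1+\eps)^4b$. Also $m\le\eps b$ by \eqref{eq:b}, so $(1+\eps)^5b$ frames suffice. A frame has $L+b+1\le(1+\eps)^2L$ rounds, and the lemma follows.
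\end{proof}

\subsection{Soundness}

Assume the No case and fix a feasible schedule $f$ for $\cF$. We follow a shrinking set of views down the levels, keeping one context common to all of them.

A \emph{state} of level $t\in\{0,\dots,m\}$ consists of:
\begin{itemize}
\item a context $K$ of length $t$;
\item a nonempty set $A\subseteq V^m$ of views that agree in their first $t$ coordinates;
\item for each $w\in A$, a safe track $\beta_w$ of length $t$ with view $w$.
\end{itemize}
Its \emph{density} is $\alpha=|A|/|V|^{m-t}\le1$. Write $f_w(g)=f(K,\beta_w,g)$, with $f_w(g)=0$ when $t=0$. A \emph{successor} is a state of level $t+1$ in which $A'\subseteq A$, the context $K'$ extends $K$, and each track $\beta'_w$ extends $\beta_w$. We mark its data with primes. The precedence constraints give $f'_w(g)\ge f_w(g)$ for all $w\in A'$ and $g\in G$.

\begin{lemma}[One Level]\label{lem:step}
Consider a state of level $t<m$ and an integer $\theta\ge0$. Suppose that each $w\in A$ has a set $P_w\subseteq G$ with $|P_w|\ge\rho|G|$ on which $f_w\ge\theta$. Then there is a successor of one of two kinds:
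\begin{itemize}
\item (Skip) $\alpha'>\Lambda\alpha$.
\item (Push) $\alpha'\ge\eps^2\alpha/32$, and for every $w\in A'$, at least $\eps|P_w|/16$ elements $g\in P_w$ have $f'_w(g)\ge\theta+(1-\eps)h$.
\end{itemize}
\end{lemma}

\begin{proof}
For $v\in V$, let $A_v=\{w\in A:w_{t+1}=v\}$ and $\alpha_v=|A_v|/|V|^{m-t-1}$. If some $\alpha_v>\Lambda\alpha$, take $A'=A_v$, append $\emptyset$ to the context, and append $(\emptyset,\emptyset)$ to each track. This is a skip. From now on assume that $\alpha_v\le\Lambda\alpha$ for all $v$.

For $w\in A$, let
\[
Z_w=\{\sigma_{t+1}:\sigma\in\Sigma^m\text{ is heavy for }P_w\},
\]
and add an arbitrary label if this set is empty. By Lemma~\ref{lem:hash}, $1\le|Z_w|\le\ell$.

Let $\cD$ be the distribution of a pair $(w,u)$ in which $w$ is uniform in $A$ and $u$ is a uniform neighbor of $w_{t+1}$. Draw $u$ from its marginal under $\cD$. Then draw $w^1,\dots,w^L$ independently from $\cD$ conditioned on $u$, and independently draw a uniform $b$-element subset $S^i$ of each $P_{w^i}$. Set
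\[
\gamma_i=\beta_{w^i}\circ(S^i,Z_{w^i}),\qquad F=\{\gamma_1,\dots,\gamma_L\}.
\]
The first two steps show that $(K,F)$ is a gate with probability at least $1/2$.

\medskip\noindent\emph{Step 1: the projected lists are disjoint.}
Fix $i\ne j$. Let $p$ be the probability that the projections of $Z_{w^i}$ and $Z_{w^j}$ to $u$ intersect. We construct a random labeling of $\Psi$, making all choices independently. For each $v$ with $A_v\ne\emptyset$, choose a uniform $w\in A_v$ and label $v$ by a uniform element of $Z_w$. For each $u$ in the support of $\cD$, choose $\tilde w$ from $\cD$ conditioned on $u$, and label $u$ by the image under $\pi_{\tilde w_{t+1}u}$ of a uniform element of $Z_{\tilde w}$. Label the remaining vertices arbitrarily.

Now draw an edge $vu$ with the distribution that $(w_{t+1},u)$ has under $\cD$. The triple $(w,u,\tilde w)$ used to label its endpoints is distributed as $(w^i,u,w^j)$. The edge is thus satisfied with probability at least $p/\ell^2$. On the other hand, a given edge $vu$ is drawn with probability $\alpha_v/(\alpha|\cE|)\le\Lambda/|\cE|$, and every labeling satisfies at most $\delta|\cE|$ edges. Hence $p\le\Lambda\ell^2\delta=1/(2L^2)$.

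By a union bound, the $L$ projected lists are pairwise disjoint with probability at least $3/4$. The lists are nonempty, so this event also forces the views to be distinct.

\medskip\noindent\emph{Step 2: the tracks are safe.}
Fix $i$ and condition on $w^i=w$. We claim that for every $\sigma\in\Sigma^m$ and every interval $I$, the variable $X=x_{t+1}^{\gamma_i}(\sigma,I)$ satisfies
\[
\Ex\,(1+\eps)^X\le\kappa(I).
\]
If $\sigma_{t+1}\in Z_w$, then $X=0$ and the claim holds. Otherwise $\sigma$ is not heavy for $P_w$, so at most a fraction $r=(1+\eps)|I|/k$ of the elements $g\in P_w$ have $g(\sigma)\in I$. Sampling without replacement gives $\Ex\binom Xj\le\binom bjr^j$ for every $j$. Therefore
\[
\Ex\,(1+\eps)^X=\sum_{j=0}^b\eps^j\,\Ex\binom Xj\le(1+\eps r)^b=\kappa(I).
\]
Applying the claim to each term of the potential gives $\Ex\,\Phi(\gamma_i)\le\Phi(\beta_w)$. The track $\beta_w$ is safe, so by Markov's inequality $\gamma_i$ is unsafe with probability at most $1/(4L)$. All $L$ tracks are thus safe with probability at least $3/4$. Together with Step 1, this shows that $(K,F)$ is a gate with probability at least $1/2$.

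\medskip\noindent\emph{Step 3: fixing the other groups.}
Call a pair $(i,g)$ with $g\in S^i$ \emph{late} if $(K,F)$ is a gate and the job \eqref{eq:gatejobs} for this pair has completion time at least $\theta+(1-\eps)h$. Suppose that $(K,F)$ is a gate. Since $S^i\subseteq P_{w^i}$ for all $i$, its $h$ jobs have distinct completion times larger than $\theta$. So at least $\eps h$ pairs are late. The experiment is symmetric in the $L$ indices. Hence, for a uniform $g\in S^1$,
\[
\Pr[(1,g)\text{ is late}]\ge\eps/2.
\]

The view $w^1$ is uniform in $A$, so $v=w^1_{t+1}$ satisfies $\alpha_v<\eps\alpha/4$ with probability at most $\eps/4$. We can therefore fix values of $v$, $u$, and $(w^i,S^i)_{i\ge2}$ such that $\alpha_v\ge\eps\alpha/4$ and $(1,g)$ is late with conditional probability at least $\eps/4$. Under this conditioning $w^1$ is uniform in $A_v$, because $u$ and the other groups depend on $w^1$ only through $v$.

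Let $A'$ be the set of $w\in A_v$ for which, conditioned further on $w^1=w$, the pair $(1,g)$ is late with probability at least $\eps/8$. Then $|A'|\ge\eps|A_v|/8$, and so $\alpha'\ge\eps^2\alpha/32$.

Fix $w\in A'$. We may generate $(S^1,g)$ by drawing a uniform $(b-1)$-element subset $S'$ of $P_w$, then a uniform $g\in P_w\setminus S'$, and setting $S^1=S'\cup\{g\}$. Hence there is a choice $S'_w$ of $S'$ for which at least
\[
\frac\eps8\,(|P_w|-b+1)\ge\frac\eps{16}|P_w|
\]
elements $g$ make $(1,g)$ late. Here we used $|P_w|\ge\rho|G|\ge2b$. Define
\[
K'=K\circ\{\gamma_2,\dots,\gamma_L\},\qquad \beta'_w=\beta_w\circ(S'_w,Z_w).
\]
The context $K'$ does not depend on $w$. For each of the elements $g$ just found, $(K,F)$ is a gate and $\beta'_w=\gamma_1-g$. So $\beta'_w$ is safe, and the late job is exactly $(K',\beta'_w,g)$. This successor is a push.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
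In the No case, $\OPT(\cF)\ge(1-\eps)mh$ in setting (A), and
\[
\OPT(\cF)\ge\frac h2\left\lfloor\frac{m}{2\lceil32\ln(2m)\rceil}\right\rfloor
\]
in setting (B).
\end{lemma}

\begin{proof}
In both settings we start from the state of level $0$ with $A=V^m$, and apply Lemma~\ref{lem:step} $m$ times.

In setting (A), we maintain at level $t$ that $\alpha\ge(\eps^2/32)^t$, and that each $w\in A$ has a set $P_w$ of size at least $(\eps/16)^t|G|\ge\rho|G|$ on which $f_w\ge t(1-\eps)h$. A skip is impossible, because it would give $\alpha'>\Lambda\alpha\ge1$. A push preserves the invariant. At level $m$ we obtain a job with completion time at least $(1-\eps)mh$.

In setting (B), a skip multiplies the density by more than $128$, and a push multiplies it by at least $1/128$. The density starts at $1$ and never exceeds $1$, so at least $m/2$ of the steps are pushes. We divide the steps into phases. When $j$ phases have been completed, we maintain sets $P_w\subseteq Q_w\subseteq G$ for $w\in A$, with sizes that do not depend on $w$, such that
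\[
f_w\ge\frac{jh}2\text{ on }Q_w,\qquad
f_w\ge\frac{(j+1)h}2\text{ on }Q_w\setminus P_w,\qquad
|Q_w|\ge(1-j\rho)|G|,\qquad |P_w|\ge\rho|G|.
\]
Initially $j=0$ and $P_w=Q_w=G$. Each step applies Lemma~\ref{lem:step} with $\theta=jh/2$. After a skip, the sets stay unchanged. After a push, we remove from each $P_w$ exactly $\lceil|P_w|/32\rceil$ elements whose new completion time is at least $(j+1)h/2$. If this leaves $|P_w|<\rho|G|$, the phase ends. We then replace both $Q_w$ and $P_w$ by $Q_w\setminus P_w$, and increase $j$ by one. Since $j\le m$ and $\rho=1/(2m)$, the new sets have size at least $(1-j\rho)|G|\ge|G|/2$, and the invariant is restored.

Each push shrinks $P_w$ by a factor of $31/32$ or better, so a phase ends after at most $\lceil32\ln(2m)\rceil$ pushes. At level $m$ we therefore have $j\ge\lfloor m/(2\lceil32\ln(2m)\rceil)\rfloor$. The sets $Q_w$ are nonempty, so some job has completion time at least $jh/2$.
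\end{proof}

Since $(3/2)^7<18$, Lemmas~\ref{lem:network}, \ref{lem:complete} and~\ref{lem:sound}, together with the running-time bound, prove Theorem~\ref{thm:reduction}.

\subsection{Multicast and Forest Scheduling Hardness}

Because $\OPT(\cF)\le\OPT(\cM)$, the Yes bound and the No bound of Theorem~\ref{thm:reduction} each hold for both instances.

\begin{proof}[Proof of Theorem~\ref{thm:np}]
Let $m=\lfloor D/2\rfloor$. Choose an integer $1/\eps\ge2$ so large that
\[
\frac{(1-\eps)m}{(1+\eps)^7}>m-\eta.
\]
In setting (A), the instance $\cM$ is built in polynomial time and has dilation $2m\le D$. An $(m-\eta)$-approximation would distinguish the Yes case from the No case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
We may assume $\eta<1/4$. Use setting (B) with $m=\lceil\log_2n_0\rceil$. The reduction takes time $n_0^{\mathrm{polylog}(n_0)}$ and has gap $\Omega(m/\log m)$. The number $n$ of vertices satisfies $\log n=O(m^4\log^5m)$, so
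\[
(\log n)^{1/4-\eta}=O\bigl(m^{1-4\eta}\log^{5/4}m\bigr)=o(m/\log m).
\]
A polynomial-time algorithm with this ratio would decide 3SAT in quasi-polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
The $m$-approximation was given in Section~\ref{sec:pre}. For the lower bounds, repeat the two preceding proofs with $\cF$ in place of $\cM$. It has height $m$, and its number of jobs is bounded by the running time of the reduction.
\end{proof}

\section{A Hash Family with Short Lists}\label{sec:hash}

It remains to prove Lemma~\ref{lem:hash}. We use a standard family that is almost $s$-wise independent, and estimate its $s$-th factorial moment as in~\cite{SSS95}.

\begin{proof}[Proof of Lemma~\ref{lem:hash}]
For $\sigma\in\{0,1\}^d$, let $p_\sigma\in\mathbb F_q[Y]$ be the polynomial of degree less than $d$ whose coefficients are the bits of $\sigma$. Since $k$ divides $q$, we can fix a map $\psi:\mathbb F_q\to[k]$ that takes each value equally often. The members of $G$ are indexed by pairs $(y,R)$, where $y\in\mathbb F_q$ and $R\in\mathbb F_q[Y]$ has degree less than $s$. They are defined by
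\[
g_{y,R}(\sigma)=\psi\bigl(R(p_\sigma(y))\bigr).
\]
The size and running-time bounds are immediate.

Suppose that $|P|\ge\rho|G|$ and that distinct inputs $\sigma^1,\dots,\sigma^\ell$ are heavy for $P$, as witnessed by colors $c_1,\dots,c_\ell$. Put
\[
X(g)=|\{i\in[\ell]:g(\sigma^i)=c_i\}|,\qquad W=X(X-1)\cdots(X-s+1),\qquad \mu=\frac\ell k=\frac{2s}\eps.
\]
Thus $W$ counts the ordered $s$-tuples of distinct indices $i$ that all satisfy $g(\sigma^i)=c_i$.

First let $g$ be uniform in $G$. The $\ell$ values $p_{\sigma^i}(y)$ are distinct except with probability at most $\ell^2d/q\le k^{-s}$. For every $y$ for which they are distinct, the colors $g(\sigma^i)$ are uniform and $s$-wise independent over the choice of $R$. Since $W\le\ell^s$ always holds,
\[
\Ex_{g\in G}\,W\le\ell^sk^{-s}+k^{-s}\ell^s=2\mu^s.
\]

Now let $g$ be uniform in $P$. Heaviness gives $\Ex_{g\in P}X>(1+\eps)\mu$. We have $W\ge\max\{X-s,0\}^s$, and the right side is a convex nondecreasing function of $X$. By Jensen's inequality,
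\[
\Ex_{g\in P}\,W\ge\bigl((1+\eps)\mu-s\bigr)^s=(1+\eps/2)^s\mu^s.
\]
As $W\ge0$ and $|P|\ge\rho|G|$, the two estimates imply $\rho(1+\eps/2)^s\le2$. But $\ln(1+\eps/2)>\eps/3$, so the choice of $s$ gives $(1+\eps/2)^s>2/\rho$. This contradiction proves the lemma.
\end{proof}

\begin{thebibliography}{DKRSTZ22}

\bibitem[ALMSS98]{ALMSS98}
S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy.
Proof verification and the hardness of approximation problems.
\emph{Journal of the ACM}, 45(3), 1998.

\bibitem[DKRSTZ22]{DKRSTZ22}
S.~Davies, J.~Kulkarni, T.~Rothvoss, S.~Sandeep, J.~Tarnawski, and Y.~Zhang.
On the hardness of scheduling with non-uniform communication delays.
In \emph{SODA}, 2022.

\bibitem[ER52]{ER52}
P.~Erd\H{o}s and R.~Rado.
Combinatorial theorems on classifications of subsets of a given set.
\emph{Proceedings of the London Mathematical Society (3)}, 2, 1952.

\bibitem[Fei98]{Fei98}
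U.~Feige.
A threshold of $\ln n$ for approximating set cover.
\emph{Journal of the ACM}, 45(4), 1998.

\bibitem[GRT26]{GRT26}
V.~Guruswami, X.~Ren, and S.~Tang.
Inapproximability of unique-machine precedence scheduling for unit-length jobs.
arXiv:2607.26590, 2026.

\bibitem[HHW21]{HHW21}
B.~Haeupler, D.~E. Hershkowitz, and D.~Wajc.
Near-optimal schedules for simultaneous multicasts.
In \emph{ICALP}, 2021. arXiv:2001.00072.

\bibitem[KMPS09]{KMPS09}
V.~S.~A. Kumar, M.~V. Marathe, S.~Parthasarathy, and A.~Srinivasan.
Scheduling on unrelated machines under tree-like precedence constraints.
\emph{Algorithmica}, 55(1):205--226, 2009.

\bibitem[LMR94]{LMR94}
F.~T. Leighton, B.~M. Maggs, and S.~B. Rao.
Packet routing and job-shop scheduling in $O(\text{congestion}+\text{dilation})$ steps.
\emph{Combinatorica}, 14(2), 1994.

\bibitem[LMR99]{LMR99}
F.~T. Leighton, B.~M. Maggs, and A.~W. Richa.
Fast algorithms for finding $O(\text{congestion}+\text{dilation})$ packet routing schedules.
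\emph{Combinatorica}, 19(3), 1999.

\bibitem[LMRR94]{LMRR94}
F.~T. Leighton, B.~M. Maggs, A.~G. Ranade, and S.~B. Rao.
Randomized routing and sorting on fixed-connection networks.
\emph{Journal of Algorithms}, 17(1), 1994.

\bibitem[MS11]{MS11}
M.~Mastrolilli and O.~Svensson.
Hardness of approximating flow and job shop scheduling problems.
\emph{Journal of the ACM}, 58(5), 2011.

\bibitem[PSW09]{PSW09}
B.~Peis, M.~Skutella, and A.~Wiese.
Packet routing: Complexity and algorithms.
In \emph{WAOA}, 2009.

\bibitem[Rag88]{Rag88}
P.~Raghavan.
Probabilistic construction of deterministic algorithms: Approximating packing integer programs.
\emph{Journal of Computer and System Sciences}, 37(2), 1988.

\bibitem[Raz98]{Raz98}
R.~Raz.
A parallel repetition theorem.
\emph{SIAM Journal on Computing}, 27(3), 1998.

\bibitem[SSS95]{SSS95}
J.~P. Schmidt, A.~Siegel, and A.~Srinivasan.
Chernoff--Hoeffding bounds for applications with limited independence.
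\emph{SIAM Journal on Discrete Mathematics}, 8(2), 1995.

\bibitem[WHH+97]{WHH97}
D.~P. Williamson, L.~A. Hall, J.~A. Hoogeveen, C.~A.~J. Hurkens, J.~K. Lenstra, S.~V. Sevast'janov, and D.~B. Shmoys.
Short shop schedules.
\emph{Operations Research}, 45(2), 1997.

\end{thebibliography}

\end{document}
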